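\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\numberwithin{equation}{section}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathfrak F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cond}{\mathsf c}
\newcommand{\eps}{\varepsilon}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\br}[1]{\langle #1\rangle}

\title{\bf Collections of infinite trees in the supercritical arboreal gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for every $d\geq5$ and every value of the edge weight, a translation-invariant Gibbs measure of the arboreal gas on $\Z^d$ has either no infinite trees or infinitely many. This confirms a conjecture of Bauerschmidt, Crawford and Helmuth and of Halberstam and Hutchcroft, with no low-temperature assumption. We also show that throughout the supercritical phase the infinite trees are arranged as in the uniform spanning forest. Two points are connected with probability of order $|x-y|^{4-d}$, the adjacency graph of the infinite trees has diameter $\lfloor (d-1)/4\rfloor$, and this graph changes qualitatively with every dimension above eight.
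\end{abstract}

\section{Introduction}

The \textbf{arboreal gas} with parameter $\beta>0$ on a finite graph is the random spanning forest that takes the value $F$ with probability proportional to $\beta^{|F|}$, where $|F|$ is the number of edges. It is Bernoulli percolation conditioned to have no cycles, and it converges to the uniform spanning tree as $\beta\to\infty$. The infinite-volume limit of the uniform spanning tree, the \textbf{uniform spanning forest} (USF), is well understood. Pemantle \cite{Pem} proved that the USF of $\Z^d$ is one tree when $d\leq4$ and has infinitely many trees when $d\geq5$. Benjamini, Kesten, Peres and Schramm \cite{BKPS} proved that the graph recording which trees touch has diameter $\lfloor(d-1)/4\rfloor$. Hutchcroft and Peres \cite{HP} showed that this graph changes with every dimension above eight, using Hutchcroft's indistinguishability theorem for collections of trees \cite{Hut} as a zero-one law.

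These results rest on Wilson's algorithm, and it is natural to ask whether they survive at finite $\beta$, where the model is not exactly solvable. Bauerschmidt, Crawford, Helmuth and Swan \cite{BCHS} proved that the arboreal gas does not percolate on $\Z^2$. Bauerschmidt, Crawford and Helmuth \cite{BCH} proved that it percolates on $\Z^d$ when $d\geq3$ and $\beta$ is large, and conjectured that the number of infinite trees changes from one to infinity above four dimensions; see also \cite{BH}. Halberstam and Hutchcroft \cite{HH} proved uniqueness for $d=3,4$ and all $\beta$, and conjectured that the supercritical model has infinitely many infinite trees when $d\geq5$. They showed that the infinite trees form the USF of the random subgraph that they span, and observed that the theorem of \cite{Hut} therefore applies to them. The difficulty is that this subgraph has long-range dependence, and nothing in its definition prevents it from being effectively low-dimensional.

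In this paper we prove the conjecture, and extend the geometric theorems of \cite{BKPS,HP} to the arboreal gas. Our only assumption on $\beta$ is that infinite trees exist.

We need a few definitions. Given a finite subgraph of $\Z^d$ and a partition of its boundary, we may consider the arboreal gas on the graph obtained by identifying the vertices in each class. Following \cite{HH}, a \textbf{Gibbs measure} is a subsequential weak limit of mixtures of such measures along an exhaustion of $\Z^d$. Limits of the model on tori are translation-invariant Gibbs measures. We call a Gibbs measure \textbf{supercritical} if it has an infinite tree with positive probability. The \textbf{component graph} $\cC$ of a forest has the infinite trees as its vertices, two of them being adjacent if they contain neighbouring points of $\Z^d$. We write $\br{xy}=1+\|x-y\|_\infty$.

\begin{thm}\label{thm:main}
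Let $d\geq5$ and $\beta>0$, and let $\mu$ be a supercritical translation-invariant Gibbs measure of the arboreal gas on $\Z^d$. Then there are infinitely many infinite trees almost surely, and there are constants $c,C>0$ such that
\[c\br{xy}^{4-d}\leq\mu(x\lr y)\leq C\br{xy}^{4-d}\qquad\text{for all }x,y\in\Z^d.\]
Moreover, $\cC$ has diameter $\lfloor(d-1)/4\rfloor$ almost surely. In particular, every two infinite trees touch if and only if $d\leq8$.
\end{thm}

The statement about the diameter is part of a more general result. A \textbf{tree with boundary} is a finite tree $T$ with at least one edge, together with a non-empty set $\partial T$ of boundary vertices. We write $T^\circ$ for the set of remaining vertices, and subtrees inherit this division. We say that $T$ is \textbf{present} at a tuple $(K_i)_{i\in\partial T}$ of distinct vertices of $\cC$ if the map $i\mapsto K_i$ extends to an injective graph homomorphism $T\to\cC$. We say that $T$ is \textbf{ubiquitous} if it is present at every such tuple. (This is called faithful ubiquity in \cite{HP}.)

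\begin{thm}\label{thm:ubiq}
In the setting of Theorem \ref{thm:main}, let $T$ be a tree with boundary. If
\begin{equation}\label{eq:density}
(d-8)\,|E(S)|\leq(d-4)\,|S^\circ|\qquad\text{for every subtree $S$ of $T$,}
\end{equation}
then $T$ is ubiquitous in $\cC$ almost surely. Otherwise it is almost surely not ubiquitous.
\end{thm}

The same criterion holds for the USF \cite{HP}. For example, when $d=9$ every five infinite trees have a common neighbour, but some six do not. See Section \ref{sec:closing} for further consequences.

The proof replaces Wilson's algorithm by a procedure in which each new path sees a fresh random environment. The environment is the Schr\"odinger field of Sabot, Tarr\`es and Zeng \cite{STZ,SZ} weighted by a determinant, which is the hyperbolic representation of \cite{BCHS} in different coordinates. The key point is that this weighted law is \emph{log-concave}. This lets us pass from the mere existence of infinite trees to moment bounds of every order, without a renormalization argument. The fact that convex functions of log-concave vectors have light lower tails is familiar from the theory of small deviations \cite{PV}. Our use of spreads, second moments and the zero-one law follows \cite{BKPS,HP}.

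We refer to \cite{LP} for background on electrical networks and the USF.

\section{Proof}

Fix $d$, $\beta$ and $\mu$ as in Theorem \ref{thm:main}, and let $\F$ denote the forest. Distances are measured in $\ell^\infty$. We write $B(x,r)$ for a box, $B_n=B(0,n)$, and $\partial B$ for the inner vertex boundary of $B$. Constants, including those implicit in $\lesssim$, may depend on $d$, $\beta$, $\mu$ and on the number of points under consideration, but never on the domain. We use the abbreviations
\[G(x,y)=\br{xy}^{2-d},\qquad K(x,y)=\br{xy}^{4-d}.\]

We begin with the two theorems that provide our zero-one law. Consider a measurable set $\cA$ of pairs $(\omega,(v_i)_{i=1}^k)$, where $\omega$ is a spanning subgraph of a given graph and the $v_i$ are vertices. It is a \textbf{tail $k$-component property} if membership is unaffected by moving each $v_i$ within its component, and by finite changes to $\omega$ that alter the component of each $v_i$ by a finite set.

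\begin{thm}[{\cite[Theorem 1.2]{Hut}}]\label{thm:Hut}
Consider an infinite, connected, locally finite graph with no non-constant bounded harmonic functions, such that every tree of its USF is one-ended almost surely. For each tail $k$-component property, either almost surely all $k$-tuples of distinct trees have the property, or almost surely none do.
\end{thm}

(The statement in \cite{Hut} also assumes that the graph is one-ended, and notes that this is redundant.)

\begin{thm}[{\cite[Theorems 1.3 and 1.4]{HH}}]\label{thm:HH}
Under a translation-invariant Gibbs measure, every infinite tree is one-ended almost surely. The subgraph $W$ of $\Z^d$ induced by the vertices of the infinite trees is almost surely connected, and given $W$ the infinite trees are distributed as the wired USF of $W$.
\end{thm}

Given that it contains the origin, $W$ is a unimodular random graph of polynomial growth. It therefore has no non-constant bounded harmonic functions \cite[Theorem 1.1]{BC}, and Theorem \ref{thm:Hut} applies to it.

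\paragraph{Wired measures.}
Let $\Lambda\subset\Z^d$ be finite. Consider the forests whose edges each have an endpoint in $\Lambda$, and whose trees each contain at most one vertex outside $\Lambda$. Let $Z_\Lambda$ be the sum of $\beta^{|F|}$ over these forests and let $\P_\Lambda$ be the corresponding probability measure. A tree is \textbf{rooted} if it contains a vertex outside $\Lambda$. If $x$ is in a rooted tree, $\gamma_x$ denotes the path from $x$ to that vertex. Define
\[\theta_\Lambda(x)=\P_\Lambda(x\text{ is in a rooted tree}),\qquad
\tau_\Lambda(x,y)=\P_\Lambda(x,y\text{ are in the same unrooted tree}),\]
so that $\theta_\Lambda(x)=1$ and $\tau_\Lambda(x,y)=0$ for $x\notin\Lambda$. Put $\zeta_\Lambda(D)=Z_{\Lambda\setminus D}/Z_\Lambda$, where a subgraph $D$ is identified with its vertex set.

The definitions give the following \textbf{Markov property}. If $Y$ is one of these forests and each tree of $Y$ is rooted, then $\P_\Lambda(Y\subseteq\F)=\beta^{|Y|}\zeta_\Lambda(Y)$, and on this event $\F\setminus Y$ has conditional law $\P_{\Lambda\setminus Y}$. Similarly, for $x\in\Lambda$ and $v\notin\Lambda$,
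\begin{equation}\label{eq:basic}
\theta_\Lambda(x)=1-\zeta_\Lambda(x),\qquad
\tau_\Lambda(x,y)=\sum_{\gamma:x\to y}\beta^{|\gamma|}\zeta_\Lambda(\gamma),\qquad
\P_\Lambda(\gamma_x\text{ ends at }v)=\beta\sum_{z\sim v}\tau_\Lambda(x,z),
\end{equation}
where $\gamma$ ranges over simple paths in $\Lambda$. All of this makes sense in any locally finite multigraph without loops, as does the next lemma. The lemma is the special case of the negative correlation conjecture in which both edges meet the wired boundary; see \cite{CR,TZ} for recent work on that conjecture.

\begin{lemma}\label{lem:mono}
If $D\subseteq\Lambda'\subseteq\Lambda$ then $\zeta_{\Lambda'}(D)\leq\zeta_\Lambda(D)$. Consequently $\theta_\Lambda$ is decreasing and $\tau_\Lambda$ is increasing in $\Lambda$.
\end{lemma}

\begin{proof}
We induct on $|\Lambda|$. By telescoping it suffices to take $D=\{x\}$. Summing over the possible values of $\gamma_x$, and then over its first step, gives
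\begin{equation}\label{eq:recursion}
\frac{Z_\Lambda}{Z_{\Lambda\setminus x}}=1+\sum_{\gamma:x\to\Lambda^c}\beta^{|\gamma|}\frac{Z_{\Lambda\setminus\gamma}}{Z_{\Lambda\setminus x}}
=1+\beta\sum_{y\sim x}\Bigl(\theta_{\Lambda\setminus x}(y)-\beta\sum_{z\sim x}\tau_{\Lambda\setminus x}(y,z)\Bigr).
\end{equation}
Here the bracket is the $\P_{\Lambda\setminus x}$-probability that $\gamma_y$ exists and does not end at $x$. By the induction hypothesis and \eqref{eq:basic}, the right-hand side can only increase when $\Lambda$ is replaced by $\Lambda'$.
\end{proof}

It follows from the lemma and from \eqref{eq:recursion} that, for disjoint $D,D'\subseteq\Lambda$,
\begin{equation}\label{eq:product}
\zeta_\Lambda(D\cup D')\leq\zeta_\Lambda(D)\zeta_\Lambda(D'),\qquad \zeta_\Lambda(D)\geq(1+2d\beta)^{-|D|}.
\end{equation}
Let $\theta=\inf_\Lambda\theta_\Lambda(x)$, which does not depend on $x$, and let $\tau=\sup_\Lambda\tau_\Lambda$.

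\begin{lemma}\label{lem:limit}
The measures $\P_\Lambda$ converge to $\mu$ as $\Lambda\uparrow\Z^d$, and $\mu$ is ergodic. Moreover $\theta=\mu(0\lr\infty)>0$, and $\tau(x,y)\to0$ as $\br{xy}\to\infty$.
\end{lemma}

\begin{proof}
Let $Y$ be a finite forest, and let $Z'_\Lambda$ be the partition function after each tree of $Y$ is contracted to a vertex. For large $\Lambda$,
\begin{equation}\label{eq:cylinder}
\P_\Lambda(Y\subseteq\F)=\beta^{|Y|}\,\zeta_\Lambda(Y)\,\frac{Z'_\Lambda}{Z_{\Lambda\setminus Y}}.
\end{equation}
The last two factors are bounded and monotone in $\Lambda$, by Lemma \ref{lem:mono} applied to $\Z^d$ and to the contracted graph. Thus $\P_\Lambda$ has a limit $\P_\infty$ that is independent of the exhaustion.

Under $\mu$, given the edges outside $B_n$, the law of the forest inside $B_n$ is a mixture of arboreal gases with boundary conditions \cite[Section 2]{HH}. Let $\Sigma_n$ be the union of the simple paths of $\F$ inside $B_n$ that join two vertices of $\partial B_n$. Given also $\Sigma_n$, the rest of the forest inside $B_n$ has law $\P_{\Lambda_n}$ with $\Lambda_n=B_{n-1}\setminus\Sigma_n$, whatever the boundary condition. Indeed, the only remaining constraints are that it be acyclic and that it not join two vertices of $\Sigma_n\cup\partial B_n$.

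By one-endedness, each vertex lies in $\Sigma_n$ for only finitely many $n$ almost surely. Hence, for every local event $A$ and tail event $A'$,
\[\mu(A\cap A')=\lim_{n\to\infty}\mu\bigl[\P_{\Lambda_n}(A)\mathbf 1_{A'}\bigr]=\P_\infty(A)\mu(A').\]
So $\mu=\P_\infty$ is tail-trivial, and thus ergodic. Similarly, $\mu(0\lr\partial B_n)=\mu[\theta_{\Lambda_n}(0)]\to\theta$. Finally, if $\|x-y\|>n$ then $\tau_\Lambda(x,y)\leq\P_\Lambda(x\lr\partial B(x,n))-\theta_\Lambda(x)$ for large $\Lambda$, so that $\tau(x,y)\leq\mu(0\lr\partial B_n)-\theta$.
\end{proof}

\paragraph{A log-concave environment.}
For $h\in\mathbb R^\Lambda$, let $H=H_\Lambda$ be the symmetric $\Lambda\times\Lambda$ matrix with diagonal $h$, with entry $-\beta$ at each pair of neighbours, and with all other entries zero. Let $\eta_x$ be $\beta$ times the number of neighbours of $x$ outside $\Lambda$. Define measures on the convex set where $H$ is positive definite by
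\[\nu_\Lambda(dh)=\exp\Bigl(-\tfrac12(1,H1)-\tfrac12(\eta,H^{-1}\eta)+(\eta,1)\Bigr)\frac{1}{\sqrt{\det H}}\prod_{x\in\Lambda}\frac{dh_x}{\sqrt{2\pi}},\qquad \Q_\Lambda=\frac{\det H}{Z_\Lambda}\,\nu_\Lambda.\]
The measure $\nu_\Lambda$ is the one studied in \cite{STZ,SZ}. Let $\psi=H^{-1}\eta$ on $\Lambda$ and $\psi=1$ off $\Lambda$. We write $\E$ for expectation under $\Q_\Lambda$.

\begin{lemma}\label{lem:field}
The measure $\Q_\Lambda$ is a probability measure. For $x,y\in\Lambda$ and $p\in\mathbb R$,
\[\E H^{-1}(x,y)=\tau_\Lambda(x,y),\qquad \E\psi_x=\theta_\Lambda(x),\qquad \E\psi_x^p=\E\psi_x^{3-p}.\]
\end{lemma}

\begin{proof}
Fix $x$, let $H'=H_{\Lambda\setminus x}$, and let $w$ be the vector equal to $\beta$ on the neighbours of $x$ and zero elsewhere. Put $s=h_x-(w,H'^{-1}w)$ and $a=\eta_x+(w,H'^{-1}\eta)>0$. Schur's formula gives $\det H=s\det H'$ and $\psi_x=a/s$. Substituting into the density, we find that
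\[\nu_\Lambda(dh)=\nu_{\Lambda\setminus x}(dh')\,\frac{e^{a-s/2-a^2/2s}}{\sqrt{2\pi s}}\mathbf 1_{s>0}\,ds .\]
The last factor is a probability density in $s$, with mean $1+a$. Thus $\nu_\Lambda$ is a probability measure whose marginal on each $\Lambda'\subseteq\Lambda$ is $\nu_{\Lambda'}$.

The path expansion of cofactors reads
\[\det H\cdot H^{-1}(x,y)=\sum_{\gamma:x\to y}\beta^{|\gamma|}\det H_{\Lambda\setminus\gamma}.\]
Since $a\det H'=\psi_x\det H$, the numbers $D_\Lambda=\nu_\Lambda[\det H]$ satisfy
\[D_\Lambda=\nu_\Lambda\bigl[(1+a)\det H'\bigr]=D_{\Lambda\setminus x}+\sum_{\gamma:x\to\Lambda^c}\beta^{|\gamma|}D_{\Lambda\setminus\gamma}.\]
This is the recursion \eqref{eq:recursion}, so $D_\Lambda=Z_\Lambda$. The first two identities follow from the path expansion and \eqref{eq:basic}. Under $\Q_\Lambda$, the conditional density of $\psi_x$ given $h'$ is proportional to $t^{-5/2}e^{-a(t+1/t)/2}$, and the substitution $t\mapsto1/t$ gives the third.
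\end{proof}

The next proposition is the heart of the proof.

\begin{prop}\label{prop:moments}
For every $p\in\mathbb R$ we have $\sup_{\Lambda,x}\E\psi_x^p<\infty$.
\end{prop}

\begin{proof}
Write the density of $\Q_\Lambda$ as $e^{-\Phi(h)}$. Then
\[\partial_x\partial_y\Phi=\psi_xH^{-1}(x,y)\psi_y+\tfrac12H^{-1}(x,y)^2 .\]
Both matrices on the right are positive definite, so $\Q_\Lambda$ is log-concave. We use two classical facts. The Brascamp--Lieb inequality \cite{BL} states that $\operatorname{Var}f\leq\E(\nabla f,(\nabla^2\Phi)^{-1}\nabla f)$. Pr\'ekopa's theorem \cite{Pre} implies that $s\mapsto\Q_\Lambda(f\leq s)$ is log-concave whenever $f$ is convex.

For $B\subseteq\Lambda$, let $m$ be the uniform probability measure on $B$ and let $\bar\psi=(m,\psi)$. We have $\partial_x\bar\psi=-\psi_x(H^{-1}m)(x)$. Keeping only the first term of the Hessian gives
\begin{equation}\label{eq:variance}
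\operatorname{Var}\bar\psi\leq\E(m,H^{-1}m)\leq(m,\tau m).
\end{equation}
Fix $p>0$ and put $\delta=4^{-p-1}$. By Lemma \ref{lem:limit} we may choose $r$, independently of $\Lambda$, so that $(m,\tau m)\leq\delta\theta^2/4$ whenever $B=B(x,r)$. Suppose that this box is contained in $\Lambda$, and let $\bar\theta=\E\bar\psi\geq\theta$. Chebyshev's and Markov's inequalities give
\[\Q_\Lambda(\bar\psi\leq\bar\theta/2)\leq\delta,\qquad \Q_\Lambda(\bar\psi\leq2\bar\theta)\geq\tfrac12.\]
Expanding $H^{-1}$ in walks expresses $\bar\psi$ as a positive combination of products of the variables $1/h_v$. Each product is log-convex, so $\log\bar\psi$ is convex. Its distribution function is therefore log-concave, and extrapolating from the two bounds above yields
\[\Q_\Lambda(\bar\psi\leq4^{-j}\bar\theta/2)\leq\delta(2\delta)^j\qquad(j\geq0).\]
Hence $\E\bar\psi^{-p}$ is bounded uniformly.

To pass from $\bar\psi$ to $\psi_x$ we use the equation $H\psi=\eta$, which reads
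\begin{equation}\label{eq:eigen}
h_v\psi_v=\beta\sum_{y\sim v}\psi_y\qquad(v\in\Lambda).
\end{equation}
By \eqref{eq:variance} with $B=\{v\}$ we have $\E\psi_v^2\leq2$, so $\Q_\Lambda(\psi_v\geq\theta/2)\geq\theta^2/8$ by the Paley--Zygmund inequality. Since $\E[h_v\psi_v]\leq2d\beta$, there is a constant $C$ such that $\Q_\Lambda(h_v\leq C)\geq\theta^2/16$. The function $s\mapsto\Q_\Lambda(h_v>s)$ is log-concave and equals $1$ at $s=0$. It follows that $h_v$ has a uniform exponential tail.

By \eqref{eq:eigen}, $\psi_v\geq\beta\psi_y/h_v$ whenever $v\in\Lambda$ and $y\sim v$. If $B=B(x,r)\subseteq\Lambda$, apply this along a path in $B$ from $x$ to the maximum of $\psi$ on $B$. Otherwise, apply it along a path in $B$ from $x$ to $\Lambda^c$. In both cases
\[\psi_x^{-1}\leq\bigl(1\vee\bar\psi^{-1}\mathbf 1_{B\subseteq\Lambda}\bigr)\prod_{v\in B\cap\Lambda}(1\vee h_v/\beta).\]
H\"older's inequality bounds $\E\psi_x^{-p/2}$. As $p$ was arbitrary, all negative moments are bounded, and the last identity of Lemma \ref{lem:field} gives the positive moments.
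\end{proof}

Give each edge of $\Z^d$ the conductance $\cond(x,y)=\beta\psi_x\psi_y$. Let $g$ be the Green function (the inverse of the Laplacian) of this network, and let $\mathbf P_x$ be the law of its random walk. By \eqref{eq:eigen}, the matrix $\psi_xH(x,y)\psi_y$ is the Laplacian of the network with zero boundary values off $\Lambda$. Lemma \ref{lem:field} and \eqref{eq:basic} therefore give, for $v\notin\Lambda$,
\begin{equation}\label{eq:wilson}
\tau_\Lambda(x,y)\leq\E[\psi_x\psi_y\,g(x,y)],\qquad
\P_\Lambda(\gamma_x\text{ ends at }v)=\E\bigl[\psi_x\mathbf P_x(\text{the walk exits $\Lambda$ at }v)\bigr].
\end{equation}

We estimate $g$ using two deterministic inequalities of Andres, Deuschel and Slowik \cite[Theorem 1.3 and Section 3]{ADS}. For a box $B$, put $N(B)=1+|B|^{-1}\sum_e(\cond(e)^{2d}+\cond(e)^{-2d})$, the sum being over edges that meet $B$. There are constants $C,\kappa$ and an increasing function $\Xi$, depending only on $d$, such that if $R$ is large and $u$ is positive and harmonic on $B=B(x,R)$ then
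\begin{equation}\label{eq:ADS}
u(x)\leq\frac{C N(B)^\kappa}{|B|}\sum_{y\in B}u(y),\qquad
\max_{B(x,R/2d)}u\leq\Xi(N(B))\min_{B(x,R/2d)}u.
\end{equation}
By Proposition \ref{prop:moments}, every moment of $N(B)$ is bounded uniformly in $B$ and $\Lambda$.

\begin{lemma}\label{lem:green}
For every $p<\infty$ we have $\|g(x,y)\|_p\lesssim G(x,y)$. In particular, $\tau\lesssim G$. Moreover, there is $c>0$ such that for all large $R$, all $x$ and all $\Lambda$,
\[\Q_\Lambda\Bigl(\min_{y\in B(x,R)}g(x,y)\geq cR^{2-d}\Bigr)\geq\frac34.\]
\end{lemma}

\begin{proof}
Let $m$ be uniform on a box of radius $R\geq0$, and let $f$ be the unit current from $m$ to infinity for unit conductances. Thomson's principle gives $(m,gm)\leq\sum_ef(e)^2/\cond(e)$. By Minkowski's inequality, $\|(m,gm)\|_p\lesssim\sum_ef(e)^2\lesssim(1+R)^{2-d}$. Since $g(x,y)\leq g(x,x)$, this proves the upper bound at bounded distances.

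For distant $x$ and $y$, take boxes $B$ and $B'$ of radius $\br{xy}/10$ about them, with uniform measures $m$ and $m'$. Applying the first inequality of \eqref{eq:ADS} in each variable gives
\[g(x,y)\lesssim N(B)^\kappa N(B')^\kappa(m,gm')\leq N(B)^\kappa N(B')^\kappa\sqrt{(m,gm)(m',gm')}.\]
The upper bound follows from H\"older's inequality, and the bound on $\tau$ from \eqref{eq:wilson}.

For the lower bound, the potential of the equilibrium measure of $B(x,R)$ equals $1$ at $x$. Thus the maximum of $g(x,\cdot)$ on $\partial B(x,R)$ is at least $1/\operatorname{Cap}(B(x,R))$. A linear test function shows that this capacity is at most $CN(B(x,3R))R^{d-2}$. Apply the second inequality of \eqref{eq:ADS} on boundedly many boxes of radius $R/2$ centred on $\partial B(x,R)$. This compares the maximum on $\partial B(x,R)$ with the minimum, up to a factor depending only on $N(B(x,3R))$. The minimum principle extends the bound to $B(x,R)$.
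\end{proof}

For a finite set $\Gamma$, write $I(\Gamma)=\sum_{w,w'\in\Gamma}G(w,w')$.

\begin{lemma}\label{lem:hit}
Let $R$ be large, let $b\in B_n$, let $Y_0,Y_1\subseteq B_n$ be disjoint, and let $\Gamma\subseteq Y_0\cap B(b,R)$ be non-empty. With $\Lambda=B_n\setminus(Y_0\cup Y_1)$,
\[\P_\Lambda(\gamma_b\text{ ends in }Y_0)\geq c\,R^{2-d}\frac{|\Gamma|^2}{I(\Gamma)}-C\sum_{u\in Y_1\cup\partial B_{n+1}}\ \sum_{w\in\Gamma}G(b,u)G(u,w).\]
\end{lemma}

\begin{proof}
A walk that visits $\Gamma$ either exits $\Lambda$ in $Y_0$, or visits $Y_1\cup\partial B_{n+1}$ and afterwards visits $\Gamma$. We estimate both probabilities and use \eqref{eq:wilson}. First,
\[\mathbf P_b(\text{hit }\Gamma)\geq\operatorname{Cap}(\Gamma)\min_{w\in\Gamma}g(b,w),\qquad
\operatorname{Cap}(\Gamma)\geq\frac{|\Gamma|^2}{\sum_{w,w'\in\Gamma}g(w,w')}.\]
By Lemma \ref{lem:green}, Proposition \ref{prop:moments} and Markov's inequality, with probability at least $1/2$ the minimum is at least $cR^{2-d}$, the denominator is at most $CI(\Gamma)$, and $\psi_b\geq c$. This gives the first term. Next, the probability of visiting $u$ and then $w$ is at most $g(b,u)g(u,w)/(g(u,u)g(w,w))$, and $1/g(u,u)\leq\sum_{e\ni u}\cond(e)$. H\"older's inequality gives the second term.
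\end{proof}

For fixed $b$ and $\Gamma$, the terms with $u\in\partial B_{n+1}$ contribute $O(n^{3-d})$.

\paragraph{Upper bounds on connections.}
As in \cite{BKPS}, the \textbf{spread} $\br U$ of a finite set $U$ is the minimum of $\prod_{pq\in\mathcal T}\br{pq}$ over all abstract trees $\mathcal T$ with vertex set $U$. For $p\in U$ and $q\in U'$ we have
\begin{equation}\label{eq:spread}
\br{U\cup U'}\leq\br U\br{U'}\br{pq},\qquad \br{U\cup\{u\}}\gtrsim\br U\min_{q\in U}\br{uq}.
\end{equation}
To see the second inequality, delete $u$ from an optimal tree and join its neighbours to the one among them that is closest to $u$.

We use the standard estimate $\sum_wG(a,w)G(b,w)\lesssim K(a,b)$, together with
\begin{align}
\sum_wG(a,w)G(b,w)\br{wv}^{-\alpha}&\lesssim K(a,b)\bigl(\br{av}^{-\alpha}+\br{bv}^{-\alpha}\bigr)\qquad(\alpha\in\{d-4,d-2\}),\label{eq:conv1}\\
G(p,u)K(u,q)&\lesssim K(p,q)\bigl(G(p,u)+G(q,u)\bigr).\label{eq:conv2}
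\end{align}
For \eqref{eq:conv1}, let $D\leq D'$ be the numbers $\br{av},\br{bv}$. The terms with $\br{wv}\geq D/2$ are handled by the standard estimate. The others contribute $O(D'^{2-d}D^{2-\alpha})$, which suffices since $\br{ab}\leq2D'$. For \eqref{eq:conv2}, consider separately the cases $\br{uq}\geq\br{pq}/2$ and $\br{uq}<\br{pq}/2$.

Now take $\Lambda=B_n$. If $U\subseteq\Lambda$ lies in a rooted tree, its \textbf{skeleton} is $\bigcup_{p\in U}\gamma_p$. Let $P(U)$ be the probability that $U$ lies in one rooted tree. For $u\in\Lambda$, let $P(U;u)$ be the probability that in addition $u$ is on the skeleton.

\begin{lemma}\label{lem:diagram}
We have $P(U)\lesssim\br U^{4-d}$ and $P(U;u)\lesssim\br U^{4-d}\sum_{p\in U}G(p,u)$. The probability that several such events occur in distinct trees is at most the product of their probabilities.
\end{lemma}

\begin{proof}
The last claim follows by summing \eqref{eq:product} over disjoint skeletons. For $v\in\Lambda$, let $A(U,v)$ be the sum of $\beta^{|Y|}\zeta_\Lambda(Y\setminus v)$ over the trees $Y$ in $\Lambda$ that are unions of paths from the points of $U$ to $v$. We claim that
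\begin{equation}\label{eq:A}
A(U,v)\lesssim\br U^{4-d}\sum_{p\in U}G(p,v).
\end{equation}
When $U=\{p\}$ this follows from $A(p,v)\leq\mathbf 1_{p=v}+\beta\sum_{z\sim v}\tau(p,z)$ and Lemma \ref{lem:green}. When $|U|\geq2$, cut $Y$ at the first vertex $w$ common to all the paths. By \eqref{eq:product},
\[A(U,v)\leq\sum_{U=U_1\sqcup U_2}\ \sum_wA(U_1,w)A(U_2,w)A(w,v),\]
where $U_1$ and $U_2$ are non-empty. Induction, \eqref{eq:conv1} and \eqref{eq:spread} give \eqref{eq:A}. The same decomposition, with $A(w,v)$ replaced by $\theta_\Lambda(w)\leq1$, gives the bound on $P(U)$.

Finally, split $U$ into the set $U_1$ of points whose path passes through $u$ and the set $U_2$ of those whose path does not. This gives $P(U;u)\leq\sum A(U_1,u)P(U_2\cup\{u\})$. If $U_2$ is empty we use \eqref{eq:A}. Otherwise $P(U_2\cup\{u\})\lesssim\br{U_2}^{4-d}\sum_{q\in U_2}K(u,q)$ by \eqref{eq:spread}, and we conclude using \eqref{eq:A}, \eqref{eq:conv2} and \eqref{eq:spread}.
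\end{proof}

Estimates under $\P_{B_n}$ pass to $\mu$, with ``rooted'' replaced by ``infinite''. To justify this, let $\zeta=\lim\zeta_\Lambda$. By \eqref{eq:cylinder} and \eqref{eq:recursion}, every finite simple path satisfies $\P_\Lambda(\gamma\subseteq\F)\lesssim(|\gamma|+1)\beta^{|\gamma|}\zeta(\gamma)$. Cutting at a marked vertex $u$ and using \eqref{eq:product}, the sum of the right-hand side over paths from $x$ to $y$ is $O(\sum_uG(x,u)G(u,y))$. By dominated convergence,
\begin{equation}\label{eq:twopoint}
\lim_{n\to\infty}\P_{B_n}(x\lr y)=\mu(x\lr y)\lesssim K(x,y).
\end{equation}
We also know that $\theta_{B_n}(x)\to\mu(x\lr\infty)$. Thus the events that $x\lr y$ and that $x$ is in a rooted tree can be approximated by local events, uniformly as $n\to\infty$, which proves the assertion. In particular,
\begin{equation}\label{eq:upper}
\mu\bigl(U_1,\dots,U_m\text{ lie in $m$ distinct infinite trees}\bigr)\lesssim\prod_{i=1}^m\br{U_i}^{4-d}.
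\end{equation}

\paragraph{Lower bounds on connections.}
We next show that \eqref{eq:upper} is sharp, even when the trees are required to touch in prescribed places.

\begin{prop}\label{prop:lower}
For each $N\geq1$ there exist $r$, $L_0$ and $c>0$ such that the following holds for $L\geq L_0$. Let $U_1,\dots,U_m$ be disjoint non-empty subsets of a box of radius $NL$, with at most $N$ points in total. Suppose that distinct points of the same set are at distance at least $L$, and that points of different sets are at distance at least $r$. Consider a family of disjoint straight segments of length $r$, each joining points of two different sets and lying at distance at least $L$ from all the other points. Then, with $\mu$-probability at least
\[cL^{(4-d)\sum_i(|U_i|-1)},\]
the sets $U_i$ lie in $m$ distinct infinite trees, and each segment contains an edge joining the trees of its two endpoints.
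\end{prop}

\begin{proof}
We work under $\P=\P_{B_n}$, and $o(1)$ refers to $n\to\infty$ with everything else fixed. Until the last paragraph, constants do not depend on $r$ or $L$.

For a vertex $a$, let $\Gamma_a=\gamma_a\cap B(a,L)$, which is empty if $\gamma_a$ does not exist. We first show that $\Gamma_a$ has mean size at least $cL^2$. Let $L/4\leq\|z-a\|\leq L/2$ and let $s\leq L/8$. Condition on $\gamma_z$, which exists with probability at least $\theta$. Apply Lemma \ref{lem:hit} with $b=a$ and $\Gamma=\{z\}$, taking $Y_0$ and $Y_1$ to be the parts of $\gamma_z\cap B_n$ inside and outside $B(z,s)$. Since $\P(u\in\gamma_z)\lesssim G(z,u)$, we obtain
\[\P\bigl(\gamma_a\text{ meets }B(z,s)\bigr)\geq c\theta L^{2-d}-C\sum_{u\notin B(z,s)}G(a,u)G(u,z)^2-o(1).\]
The sum is $O(L^{2-d}s^{4-d})$. Fixing a large $s$ and summing over $z$ proves the claim.

By \eqref{eq:product} and \eqref{eq:A}, the probability that $\gamma_a$ visits $u$ and then $w$ is $O(G(a,u)G(u,w))$. So $|\Gamma_a|^2$ has mean $O(L^4)$ and, since $\sum_wG(u,w)^2<\infty$, $I(\Gamma_a)$ has mean $O(L^2)$. Call $\gamma_a$ \textbf{good} if $|\Gamma_a|^2/I(\Gamma_a)\geq c_0L^2$. The Paley--Zygmund and Markov inequalities show that, for a suitable $c_0>0$ and all large $L$ and $n$, the path $\gamma_a$ exists and is good with probability at least $c_0$.

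Choose a point $a_i\in U_i$ for each $i$. By the Markov property and Lemma \ref{lem:mono}, all the paths $\gamma_{a_i}$ exist with probability at least $\theta^m$. By Lemma \ref{lem:diagram}, they exist and are disjoint with probability at least $\theta^m-Cr^{4-d}$. By \eqref{eq:product}, their joint law on disjoint tuples is dominated by the product of their marginal laws, and this product has total mass $\theta^m+o(1)$. It follows that
\[p_0:=\P(\text{the paths $\gamma_{a_i}$ exist and are disjoint and good})\geq c_0^m-Cr^{4-d}-o(1).\]

We now attach the remaining points one at a time. Let $U_j'\subseteq U_j$ consist of $a_j$ and the points among the first $t$ that belong to $U_j$. Let $p_t$ be the probability that the $\gamma_{a_j}$ are good and the sets $U'_j$ lie in distinct rooted trees. Suppose that the next point is $b\in U_i$. Condition on the skeletons, and apply Lemma \ref{lem:hit} with $R=3NL$ and $\Gamma=\Gamma_{a_i}$. Here $Y_0$ is the skeleton of $U'_i$ and $Y_1$ is the union of the other skeletons, both intersected with $B_n$. The first term in that lemma is at least $c_1L^{4-d}$. By Lemma \ref{lem:diagram}, the expectation of the second term on the event defining $p_t$ is at most $o(1)$ plus a constant multiple of
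\[L^{(4-d)t}\sum_{j\neq i}\ \sum_{p\in U_j',\,q\in U'_i}\ \sum_{u,w}G(b,u)G(p,u)G(u,w)G(q,w).\]
By \eqref{eq:conv1}, the sum over $u$ and $w$ is $O\bigl(K(b,p)(K(b,q)+K(p,q))\bigr)$. The three points $b,p,q$ are at mutual distances at least $r$, and $\|b-q\|\geq L$, so that $p$ is at distance at least $L/2$ from $b$ or from $q$. The sum is therefore $O(r^{4-d}L^{4-d})$, and
\[p_{t+1}\geq c_1L^{4-d}p_t-Cr^{4-d}L^{(4-d)(t+1)}-o(1).\]
Fixing $r$ large enough, we obtain $p_t\geq cL^{(4-d)t}-o(1)$ for every $t$ up to $\sum_i(|U_i|-1)$.

It remains to deal with the segments. By Lemma \ref{lem:diagram}, requiring some segment to meet a skeleton other than those of its endpoints costs a further factor $O(rL^{2-d})$. For large $L$ we may therefore discard this event. On each segment, choose vertices $u$ and $u'$ of the two skeletons with no skeleton vertex between them. Given the skeletons, the Markov property and \eqref{eq:product} show that, with probability at least $(\beta/(1+2d\beta))^{rN}$, the subpath of each segment from $u$ to the vertex before $u'$ lies in $\F$. The next edge of the segment then joins the two trees. We conclude by letting $n\to\infty$.
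\end{proof}

We now prove the two halves of Theorem \ref{thm:ubiq}. Note first that Proposition \ref{prop:lower}, applied to singletons, gives at least $m$ infinite trees with positive probability for every $m$. By ergodicity, there are infinitely many almost surely.

\begin{prop}\label{prop:suff}
A tree with boundary that satisfies \eqref{eq:density} is ubiquitous almost surely.
\end{prop}

\begin{proof}
When $d\leq8$ it suffices to treat a single edge with two boundary vertices, since $\cC$ is then an infinite complete graph. We make this reduction.

Write $E=E(T)$, and take $r$ from Proposition \ref{prop:lower} with $N=100|E|$. Fix points $x_i$, $i\in\partial T$, at mutual distances at least $r$. Number the edges of $T$ by $\lambda_e\in\{1,\dots,|E|\}$ and let $\mathbf e$ be a coordinate vector. For $L=N^k$ with $k$ large, put $Q_e=B(10\lambda_eL\mathbf e,L)$. Given $z=(z_e)\in\prod_eQ_e$, assign $z_e$ to one endpoint of $e$ and $z_e+r\mathbf e$ to the other. Let $U_i$ consist of the points assigned to $i$, together with $x_i$ if $i\in\partial T$. Let $\cE(z)$ be the event of Proposition \ref{prop:lower} for these sets and the segments from $z_e$ to $z_e+r\mathbf e$. Then
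\[\mu(\cE(z))\gtrsim\pi(L):=L^{(4-d)(2|E|-|T^\circ|)}.\]
Let $X_k$ be the average of $\mathbf 1_{\cE(z)}/\pi(L)$ over $z$, so that $\mu[X_k]\gtrsim1$.

Consider $z$ at scale $L$ and $z'$ at scale $L'\geq L$, with sets $U_i$ and $U'_j$. On $\cE(z)\cap\cE(z')$, let $M$ be the set of $j$ such that $U'_j$ lies in the same tree as some $U_i$. This matches $M$ injectively with vertices of $T$, and each boundary vertex is matched with itself. Put $\rho_e=\br{z_ez'_e}$ if $L=L'$, and $\rho_e=L'$ otherwise. If $j$ is matched with $i$, repeated use of \eqref{eq:spread} gives $\br{U_i\cup U'_j}\gtrsim\br{U_i}\prod_{e\ni j}\rho_e$. Hence \eqref{eq:upper} yields
\[\mu\bigl(\cE(z)\cap\cE(z')\bigr)\lesssim\pi(L)\pi(L')\sum_{M\supseteq\partial T}L'^{(4-d)|M\cap T^\circ|}\prod_{e\in E}\Bigl(\frac{L'}{\rho_e}\Bigr)^{(d-4)|e\cap M|}.\]
If $L'>L$ the sum is bounded. If $L'=L$, we average over each $z'_e$. An edge with at most one endpoint in $M$ contributes $O(1)$. An edge with both endpoints in $M$ contributes $O(L^{d-8})$ if $d>8$ and $O(\log L)$ if $d\leq8$. Applying \eqref{eq:density} to each component of the subgraph induced by $M$, we find in all cases that
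\[\mu[X_kX_{k'}]\lesssim1+k\mathbf 1_{k=k'}.\]
By the Cauchy--Schwarz inequality, $\sum_{k=\ell}^{2\ell}X_k$ is positive with probability bounded below as $\ell\to\infty$. So with positive probability $X_k>0$ for infinitely many $k$.

Let $\cA$ be the following property of $(\omega,(v_i)_{i\in\partial T})$ in the graph $W$. For every finite set of vertices there is a finite set $B$ containing it, and there are distinct infinite components $C_i$, $i\in T$, of $\omega\setminus B$, such that $C_i$ is adjacent to $C_j$ whenever $ij\in E$, and $C_i$ lies in the $\omega$-component of $v_i$ whenever $i\in\partial T$. This is a tail $|\partial T|$-component property.

For each finite $B$, all but finitely many vertices of $W$ lie in infinite components of $\F\setminus B$. Thus the trees of the points $x_i$ have $\cA$ whenever $X_k>0$ infinitely often. By Theorems \ref{thm:Hut} and \ref{thm:HH}, with positive probability \emph{every} tuple of distinct infinite trees has $\cA$. This event is translation-invariant, so it has probability one. Finally, by one-endedness, distinct infinite components of $\F\setminus B$ lie in distinct trees. So $T$ is present at every tuple that has $\cA$.
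\end{proof}

For the converse, define the \textbf{excess} of a tree with boundary by
\[\Delta(S)=(d-8)|E(S)|-(d-4)|S^\circ|=(d-4)(|\partial S|-1)-4|E(S)|.\]

\begin{prop}\label{prop:nec}
Suppose that $\Delta(T)>0$ and that $\Delta(S)\leq0$ for every proper subtree $S$. The probability that the points $(x_i)_{i\in\partial T}$ lie in distinct infinite trees at which $T$ is present tends to zero as their mutual distances tend to infinity.
\end{prop}

\begin{proof}
The hypothesis forces $d>8$ and $|\partial T|\geq2$. The excess is additive when a tree is split at a boundary vertex, so each $i\in\partial T$ is a leaf. Let $e(i)$ be the edge containing it.

If $T$ is present, then for each $e\in E=E(T)$ there is an edge of $\Z^d$ joining the two corresponding trees. Let $z_e$ be one of its endpoints. Moving points by a bounded distance changes a spread by a bounded factor. By \eqref{eq:upper}, the probability in question is thus at most a constant multiple of
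\begin{equation}\label{eq:form}
\sum_{\mathcal T}\ \sum_{z\in(\Z^d)^E}\ \prod_{i\in\partial T}K(x_i,z_{e(i)})\prod_{ef\in\mathcal T}K(z_e,z_f).
\end{equation}
Here $\mathcal T$ is obtained by choosing, for each $j\in T^\circ$, an abstract tree on the set of edges containing $j$, and taking the union. Since $T$ is a tree, $\mathcal T$ is a tree with vertex set $E$.

Fix $\mathcal T$ and put $\sigma=1-4/d-\eps$ with $\eps>0$ small, so that $K(0,\cdot)\in\ell^{1/\sigma}$. Root $\mathcal T$ arbitrarily. If $D\subseteq E$ consists of some $e$ and all its descendants, then $D$ is the edge set of a subtree of $T$. So is $E\setminus D$, when it is non-empty. Define
\[\alpha(D)=\sigma|\partial D|-(1-\sigma)(|D|-1)=1+\frac{\Delta(D)}d-\eps\bigl(|\partial D|+|D|-1\bigr).\]
If $D\neq E$ then $\Delta(T)=\Delta(D)+\Delta(E\setminus D)+d-4$, so that $-(d-4)<\Delta(D)\leq0$. For small $\eps$ we therefore have $1-\sigma<\alpha(D)\leq1$ for every $D\neq E$, and $\alpha(E)>1$.

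Now sum over the variables from the leaves of $\mathcal T$ towards the root. We claim that the function of $z_e$ produced by $D$ lies in $\ell^{1/\alpha(D)}$. Indeed, by Young's inequality, convolution with $K$ lowers the reciprocal exponent by $1-\sigma$; this is where we need $1-\sigma<\alpha(D)\leq1$. By H\"older's inequality, reciprocal exponents add under products. At the root we obtain a function in $\ell^{1/\alpha(E)}\subseteq\ell^1$.

This shows that the inner sum in \eqref{eq:form} is bounded by the product of the $\ell^{1/\sigma}$ norms of its kernels, even if they are replaced by arbitrary translation-invariant kernels. For finitely supported kernels, the sum vanishes once the $x_i$ are far enough apart. The claim follows by approximation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ubiq}]
The first assertion is Proposition \ref{prop:suff}. If \eqref{eq:density} fails, let $S$ be a minimal subtree of positive excess. By Proposition \ref{prop:lower}, distant points lie in distinct infinite trees with probability bounded below. By Proposition \ref{prop:nec}, with positive probability $S$ is absent at some tuple of distinct trees. Since there are infinitely many trees, this tuple extends to one at which $T$ is absent. Ergodicity completes the proof.
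\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We have already seen that there are infinitely many infinite trees. The upper bound on $\mu(x\lr y)$ is \eqref{eq:twopoint}. The lower bound is the case $m=1$ of Proposition \ref{prop:lower} at large distances, and follows from \eqref{eq:product} at bounded distances.

A path of length $\ell$ whose boundary is its two endpoints has excess $d-4-4\ell$, and its proper subtrees have non-positive excess. The path of length $\lceil(d-4)/4\rceil=\lfloor(d-1)/4\rfloor$ is therefore ubiquitous, which bounds the diameter from above. Proposition \ref{prop:nec} applies to each shorter path. So with positive probability two distant points lie in distinct infinite trees that are joined by no shorter path. The lower bound on the diameter follows by ergodicity.
\end{proof}

\section{The component graph determines the dimension}\label{sec:closing}

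Condition \eqref{eq:density} does not involve $\beta$. The ubiquitous trees are therefore the same throughout the supercritical phase, and the same as for the USF. As in \cite{HP}, they separate all high dimensions.

\begin{corollary}
For each $d\geq8$ there is a tree with boundary that is almost surely ubiquitous for every supercritical translation-invariant Gibbs measure on $\Z^d$, and almost surely not ubiquitous for every such measure in any higher dimension.
\end{corollary}

\begin{proof}
For $d=8$, take a single edge with two boundary vertices. For $d\geq9$, put $\alpha=(d-4)/4>1$. Take a path with vertices $0,\dots,d-7$, and attach a new leaf at each of the positions $\lceil j\alpha\rceil-j$ for $j=1,2,3$. Let the boundary consist of the five leaves, numbered $0,\dots,4$ along the path. Condition \eqref{eq:density} says that a subtree with $b$ boundary vertices has at least $(b-1)\alpha$ edges.

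The subtree spanned by the leaves $i,\dots,j$ has $\lceil j\alpha\rceil$ edges if $i=0$, and $\lceil j\alpha\rceil-\lceil i\alpha\rceil+1$ edges otherwise. In both cases this is at least $(j-i)\alpha$. Omitting an intermediate leaf removes one edge and lowers the requirement by $\alpha$. So \eqref{eq:density} holds in dimension $d$. The whole tree has five boundary vertices and exactly $d-4$ edges, so it violates \eqref{eq:density} in every higher dimension.
\end{proof}

Two questions remain open here. First, translation invariance entered through Theorem \ref{thm:HH} and the Liouville property of $W$, and our results say nothing about Gibbs measures that are not translation-invariant. Second, \cite{HP} also classifies ubiquitous graphs with cycles, and uses hypergraphs to separate the dimensions $5,6,7$ and $8$. We expect those classifications to hold for the arboreal gas, but have not proved them.

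\end{document}
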